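# Loop condensation from the spectral gap in the triangular lattice quantum dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transition graph loops of the Rokhsar–Kivelson (RK) wavefunction on the triangular lattice, which Monte Carlo calculations have identified as a critical loop gas. Starting from Xu's recent theorem that the RK Hamiltonian is gapped, we prove that for every periodic reference dimerization all loops are finite and every triangle is surrounded by infinitely many of them. We obtain quantitative results when the reference has threefold rotational symmetry or is itself drawn from the RK state. In these cases loops occur uniformly on all scales, their length distribution lies between two power laws, and the size exponent of the longest loop lies strictly between 1 and 2. The gap takes the place of the positive correlation inequality used in planar percolation theory.

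## 1. Introduction

The quantum dimer model (QDM) of Rokhsar and Kivelson [1] is a standard setting for topological order. On the triangular lattice, Moessner and Sondhi [2] found a $Z_2$ liquid at and near the RK point, where dimer correlations decay exponentially [3]. A proof that this liquid is gapped has recently been given by Xu [4].

Topological order is often pictured as a condensation of loops [5], and a dimer state becomes a loop state when a reference dimerization is superimposed on it [6]. Herdman and Whaley [7] sampled these transition loops at the RK point. They found a length distribution $P_\ell(s)\sim s^{-p}$ with $p=2.12\pm0.01$, and a longest loop of fractal dimension $D_f=1.751\pm0.001$. These are close to the values $15/7$ and $7/4$ for critical percolation hulls. Their transition to the columnar crystal has since been located exactly [8, 9], large loops have been seen in samples of the liquid [9], and related dimer-loop models have been studied [10]. To our knowledge, however, criticality of the loops has not been proved, and even an infinite loop visiting a positive fraction of the sites has not been excluded. The determinantal method for double-dimer loops [11] requires a bipartite lattice.

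In this paper we prove that the loops are critical, in the sense of theorems 1 and 2 below. The obstacle is that the general theorems on planar percolation [12, 13] assume that increasing events are positively correlated, which is not known here. Without this assumption, crossing estimates have been studied for small perturbations of independent percolation [14], and long loops can be produced by superposition arguments [15]. Closest to our method is that of Glazman, Harel and Zelesko [16], who recover positive correlations in the loop $O(n)$ model by conditioning on part of the configuration. Our conditioning destroys the colour symmetry that their argument uses. We instead combine several different conditionings by means of the gap.

The paper is organized as follows. Section 2 reviews the RK point, and section 3 defines the loop ensembles and states the results. Sections 4 and 5 derive constraints on loop crossings from the gap. We apply these to periodic references in section 6, and to threefold symmetric ensembles in sections 7 and 8.

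## 2. The triangular lattice QDM at the RK point

A dimerization is a set of links covering each site exactly once. A plaquette is a rhombus made of two triangles, and it is flippable if two of its sides carry dimers. Let $|a_p\rangle$ and $|b_p\rangle$ be the two flippable states of the plaquette $p$. At the RK point,

$$H_{\rm RK}=2t\sum_p Q_p,\qquad Q_p=\tfrac12\big(|a_p\rangle-|b_p\rangle\big)\big(\langle a_p|-\langle b_p|\big). \tag{1}$$

The projector $1-Q_p$ averages a function of the dimerization over the flip of $p$. On a torus, flips preserve four winding parity sectors. A dimerization with no flippable plaquette is called frozen.

We use two results from the preprint [4], both for $L\times L$ tori with $L$ even and large.

**(X1)** The non-frozen dimerizations of each sector are connected by plaquette flips, and make up all but an exponentially small fraction of the sector. On each of these four classes, $H_{\rm RK}$ has a gap bounded below independently of $L$. This is theorem A(a,b) of [4].

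**(X2)** The equal-amplitude states of the four sectors have a common local limit as $L\to\infty$. Indeed, every limit point is a frustration-free state of the RK Hamiltonian enlarged by six- and eight-link flips, and that state is unique by theorem B(c) of [4].

We write $\mu$ for the law of the dimers in the limit state. By uniqueness it has all the lattice symmetries. As a limit of uniform measures, it gives equal weight to all fillings of a finite region that are compatible with the dimers outside.

## 3. Transition loops of the dimer liquid

Let $C$ have law $\mu$, and let $R_0$ be a reference dimerization. The links lying in exactly one of $C$ and $R_0$ form disjoint self-avoiding curves. We call these *loops*, whether they are closed or doubly infinite. We consider two ensembles:

* In a *periodic ensemble*, $R_0$ is fixed and doubly periodic. This includes the columnar and $\sqrt{12}\times\sqrt{12}$ references of [7].
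* In the *double-dimer ensemble*, $R_0$ is an independent sample of $\mu$.

An ensemble is *threefold symmetric* if it is invariant under a rotation by $2\pi/3$. The double-dimer ensemble has this symmetry. So does the following reference with $\sqrt{12}\times\sqrt{12}$ order: in each 12-site hexagon, match the three inner sites symmetrically to three boundary sites, and pair the other six along the boundary.

**Theorem 1.** *In every periodic ensemble and in the double-dimer ensemble, almost surely all loops are finite and every triangle is surrounded by infinitely many loops.*

Let $B(x,r)$ be the closed disc of radius $r$ about $x$, in units of the link length. Following [7], let $P_\ell(s)$ be the mean number per site of loops of length $s$. Let $s(\ell_M)$ be the length of the longest loop contained in $B(0,L)$.

**Theorem 2.** *For each threefold symmetric ensemble there are constants $c,K>0$ with the following properties.*

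*(a) For all $x$ and all $1\le r<r'$, with probability at least $1-K(r/r')^c$ some loop contained in $B(x,r')$ surrounds $B(x,r)$.*

*(b) With probability tending to one as $L\to\infty$,*
$$L^{1+c}\le s(\ell_M)\le L^{2-c}.$$

*(c) For all $s\ge1$,*
$$K^{-1}s^{-1+c}\le\sum_{s'\ge s}s'P_\ell(s')\le Ks^{-c}.$$

In particular, the exponents satisfy $1<D_f<2$ and $2<p<3$ whenever they exist. Below, $c$ and $K$ denote positive constants that may change from line to line.

For the proofs we colour the triangles $+$ or $-$ so that the colour changes exactly across loops, and choose the overall sign by a fair coin. We write $\mathbb P$ for the joint law of dimers and colours. It is invariant under reversal of all colours. It is also invariant under translations by $\Lambda$, the triangular lattice dilated by a suitable integer $q$. Functions are called even or odd according to their behaviour under colour reversal. A function is *supported* in a set if it is determined by the links and triangles meeting that set, and *local* if the set can be taken bounded.

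A *strand* of a disc is a connected component of the intersection of the loops with the disc. A *chord* is a strand that ends on the boundary. Boundaries are taken in general position, so that they avoid sites and cross links transversally.

## 4. Plaquette flips as independent percolation

Divide the plaquettes into *layers*, each consisting of the translates of one plaquette by four times the lattice vectors. The plaquettes of a layer are disjoint. In the double-dimer ensemble we use each layer twice, once for $C$ and once for $R_0$. Number the layers $1,\dots,m$.

Flipping a plaquette reverses the colours of its two triangles and preserves $\mathbb P$. Let $\mathcal F_i$ record the whole configuration except the orientations and colours of the flippable plaquettes of layer $i$. Given $\mathcal F_i$, these orientations are independent fair bits. They are of two kinds, and the kind is determined by $\mathcal F_i$.

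* If the short diagonal of the plaquette is not a loop link, its two triangles have the same colour. We identify the bit with this colour.
* If the diagonal is a loop link, a single arc passes through all four corners in either orientation. The flip only deforms this arc, within an arbitrarily small neighbourhood of the plaquette. We call such a bit *inert*.

Given $\mathcal F_i$ we may therefore use two inequalities for independent bits. Harris's inequality [17] states that increasing events are positively correlated. Reimer's inequality [18] states that the probability that two events are guaranteed by disjoint sets of bits is at most the product of their probabilities.

To pass from the conditional laws to $\mathbb P$, put $\Pi_i=\mathbb E[\,\cdot\,|\mathcal F_i]$ and $T=\Pi_1\cdots\Pi_m$. Each $\Pi_i$ enlarges supports by at most 2. Moreover $\Pi_i(fg)=(\Pi_if)(\Pi_ig)$ when the supports of $f$ and $g$ are more than 2 apart. Hence

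$$T^j(fg)=(T^jf)(T^jg)\quad\text{if the supports are more than } 4mj \text{ apart.} \tag{2}$$

**Lemma 1.** *There is $\theta<1$ such that $\|Tf\|\le\theta\|f\|$ for every $f\in L^2(\mathbb P)$ of mean zero.*

*Proof.* Local functions are dense and $T$ preserves parity, so we may treat local even and local odd functions separately. Take a torus of side $L$ divisible by $8q$. Give it the uniform measure on one of the classes in (X1), or on a product of two classes in the double-dimer ensemble. We denote its averages and norms by $\mathbb E_L$ and $\|\cdot\|_L$.

On the torus, $T$ is a product of all the projectors $1-Q_p$. The detectability lemma [19, 20] concerns a frustration-free sum of projectors with gap $\gamma$, in which each projector fails to commute with at most $g$ others. It bounds such a product by $(1+\gamma/g^2)^{-1/2}$ on the orthogonal complement of the ground space. By (X1), $T$ therefore contracts functions of mean zero by a factor $\theta_0<1$ independent of $L$. Even functions depend only on the dimers, so (X2) proves the lemma for them.

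For odd $f$ we use a translation argument in the spirit of Lieb, Schultz and Mattis [21]. Choose the sectors so that a closed path winding once horizontally crosses loops an odd number of times. Lifted to the plane, the colouring then changes sign under horizontal translation by $L$. Let $\tau$ be the horizontal translation by $L/2$, which preserves the torus measure and the layers. The product $f\cdot\tau f$ is even, so it is a function of the torus dimers. It changes sign under $\tau$, because $\tau^2f=-f$. Its mean is therefore zero, and (2) gives, for large $L$,

$$\|(Tf)\cdot\tau(Tf)\|_L\le\theta_0\|f\cdot\tau f\|_L. \tag{3}$$

For a local even function $h$, fixed $j$ and large $L$, we have $\mathbb E_L[h\cdot\tau h]=\mathbb E_L[T^jh\cdot\tau T^jh]$. This differs from $(\mathbb E_Lh)^2$ by at most $\theta_0^{2j}\|h\|_L^2$. Thus $\mathbb E_L[h\cdot\tau h]\to(\mathbb Eh)^2$. Applying this to $h=f^2$ and $h=(Tf)^2$ in (3) yields $\|Tf\|^2\le\theta_0\|f\|^2$. ∎

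For $f$ of mean zero, lemma 1 and a telescoping sum give $(1-\theta)\|f\|\le\|f-Tf\|\le\sum_i\|f-\Pi_if\|$. Consequently

$$\operatorname{Var}f\le K\sum_{i=1}^m\mathbb E\operatorname{Var}(f|\mathcal F_i). \tag{4}$$

Thus a quantity that is nearly unchanged by resampling any one layer is nearly constant. As in [19], combining (2) with lemma 1 also gives

$$|\operatorname{Cov}(f,g)|\le Ke^{-cd}\|f\|\,\|g\| \tag{5}$$

for local functions of either parity whose supports are a distance $d$ apart. In particular, $\mathbb P$ is ergodic under $\Lambda$.

We next show that any count of strands is determined up to a factor of order one.

**Lemma 2.** *There is a constant $K_0$ such that, for any disc and any fixed family of curves, the number $N$ of strands of the disc belonging to the family satisfies $\operatorname{Var}\log(1+N)\le K_0$.*

*Proof.* Fix a layer, and say that two strands *conflict* if they meet the same plaquette of that layer. Let $N'$ be the largest number of the $N$ strands that can be chosen without conflicts. We claim that

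$$N/\kappa\le N'\le N \tag{6}$$

for an absolute constant $\kappa$.

We use the sampling argument of [22]. A plaquette meets at most $\kappa_0$ strands, for an absolute constant $\kappa_0$. Retain each of the $N$ strands independently with probability $1/2$. Join two retained strands by a segment inside a plaquette whenever they are the only retained strands meeting it. Contracting the strands gives a planar graph, so at most $3N$ pairs are joined. Each conflicting pair is joined with probability at least $2^{-\kappa_0}$. There are therefore at most $3\cdot2^{\kappa_0}N$ conflicting pairs, and Turán's theorem gives (6).

Given $\mathcal F_i$, the presence of a strand is guaranteed by the bits of the plaquettes it meets. By Reimer's inequality, $u(n)=\mathbb P(N'\ge n|\mathcal F_i)$ satisfies $u(n+n')\le u(n)u(n')$. Let $n_0$ be the least integer with $u(n_0)\le1/2$. Then

$$u(jn_0)\le2^{-j},\qquad\text{and}\qquad 1-u(n)\le1-2^{-1/j}\le1/j\quad\text{if } jn<n_0.$$

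Both conditional tails of $\log[(1+N')/n_0]$ thus decay at least exponentially, with absolute constants. By (6), $\operatorname{Var}(\log(1+N)|\mathcal F_i)$ is bounded by an absolute constant. Now apply (4). ∎

## 5. Loop crossings of an annulus

For topological discs $U\subset D$, let $b(U,D)$ be the number of chords of $D$ that meet $U$. This number can only increase when $U$ grows or $D$ shrinks. Define

$$\lambda(r,r')=\mathbb E\log\big[1+b\big(B(0,r),B(0,r')\big)\big].$$

Our central estimate says that $\lambda$ cannot stay nearly constant over several scales unless it is nearly zero. It requires no rotational symmetry.

**Proposition 3.** *For every $\eta>0$ there is $\varepsilon>0$ with the following property. Suppose that $r_1\ge1/\varepsilon$ and $r_{j+1}\ge100r_j$ for $j=1,\dots,5$. If the numbers $\lambda(r_i,r_j)$, $1\le i<j\le6$, lie in an interval of length $\varepsilon$, then they are all less than $\eta$.*

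*Proof.* Suppose there is a sequence of counterexamples with $\varepsilon\to0$. We say that an event holds *typically* if its probability tends to one along the sequence, uniformly in the points chosen below. These points always lie in $\Lambda\cap B(0,10r_3)$. Put $D=B(0,r_5)$ and

$$n=b(B(0,r_4),D),\quad n_1(x)=b(B(x,r_1),B(x,r_6)),\quad n_2(x)=b(B(x,r_2),B(x,r_3)).$$

By lemma 2 and the Cauchy–Schwarz inequality, $\lambda=\lambda(r_4,r_5)$ obeys $\lambda^2\le\mathbb P(n\ge1)(K_0+\lambda^2)$. It therefore suffices to show that, along a subsequence, $n=0$ typically.

Monotonicity gives $n_1(x)\le n$ and $n_1(x)\le n_2(x)$. The logarithms of the two ratios

$$\frac{1+n}{1+n_1(x)},\qquad\frac{1+n_2(x)}{1+n_1(x)} \tag{7}$$

are thus non-negative, and their means are at most $\varepsilon$. Both ratios tend to one in probability.

We refer to the chords counted by $n_2(x)$ as the *local chords* at $x$. Call a chord of $D$ *regular at $x$* if it meets $B(x,r_1)$ and contains only one local chord at $x$. At least $n_1(x)$ chords of $D$ meet $B(x,r_1)$, and each of them contains a local chord. Of the $n$ chords, the number that are not regular at $x$ is therefore at most $(n-n_1(x))+(n_2(x)-n_1(x))$.

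Fix an integer $k_0>\kappa$ and put $k=\min(n,k_0)$. By (7), for any four points the following statements hold typically:

* At least $k$ chords are regular at all four points.
* At each point, $\min(n_2(x),k_0)=k$.
* If $k<k_0$, then $n_1(x)=n_2(x)=n=k$ at each point.

Choose $x,y$ with $|x-y|\ge3r_3$. The variables $\min(n_2(x),k_0)$ and $\min(n_2(y),k_0)$ are typically equal, and by (5) they are asymptotically independent. Along a subsequence, $k$ therefore typically equals a constant. We rule out every nonzero value.

*Case 1: $k$ is even and $0<k<k_0$.* The $k$ local chords cut $B(x,r_3)$ into $k+1$ pieces. No other strand separates two of these chords, since it would be a chord meeting $B(x,r_2)$. Each piece therefore has a single colour along its bounding chords. Let $\chi(x)$ be the sum of these $k+1$ colours, and put $\chi(x)=0$ if $n_2(x)\ne k$. This is a bounded odd function supported in $B(x,r_3)$. It is typically nonzero, because $k+1$ is odd.

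The arrangement of the pieces is determined by which side of each chord faces each of the others. For two given chords, this can be read from a segment in $B(x,r_2)$ that joins them and meets them only at its ends. By regularity, the same segment gives the same answer for the corresponding chords of $D$. Thus $\chi(x)$ typically equals the analogous sum for the $k$ chords of $D$, and so does $\chi(y)$. It follows that $\mathbb E[\chi(x)\chi(y)]\ge1-o(1)$. This contradicts (5), since odd functions have mean zero.

*Case 2: $k$ is odd and $k<k_0$.* Let $G$ be the typical event that $n$, and both $n_1$ and $n_2$ at $x$ and at $y$, all equal $k$. On $G$, direct each of the $k$ chords so that the colour $+$ is on its left. Let $S$ be the number that visit $B(x,r_2)$ before $B(y,r_2)$, minus the number that do the reverse. Put $S=0$ outside $G$. This is an odd function. We show that $|S|=1$ on $G$, and that $S$ is nearly unchanged by resampling any layer.

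Fix a layer $i$. Choose topological discs $U_x,U_y,D'$ whose boundaries avoid the plaquettes of this layer, with

$$B(x,r_1)\subset U_x\subset B(x,r_2),\quad B(y,r_1)\subset U_y\subset B(y,r_2),\quad D\subset D'\subset B(0,2r_5).$$

Let $W$ be $D'$ with the interiors of $U_x$ and $U_y$ removed. A *tripod* consists of three paths in $W$, disjoint except for a common starting point, that end on $\partial U_x$, $\partial U_y$ and $\partial D'$. It is clockwise or counterclockwise according to the cyclic order of these three legs. Two disjoint tripods have opposite orientations: collapsing each boundary curve to a point turns their union into a theta graph on the sphere.

Let $A$ be the event that the interior of the $+$ region contains a counterclockwise tripod. Let $A'$ be the corresponding event for a clockwise tripod. Given $\mathcal F_i$, both events are unaffected by the inert bits and increasing in the other bits.

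On $G$, monotonicity shows that the $k$ chords extend to $k$ distinct chords of $D'$. Each of these contains exactly one local chord at $x$ and one at $y$, and there are no other local chords. Consequently each pair of boundary curves of $W$ is joined by exactly $k$ loop arcs. These arcs cut $W$ into rectangles and two hexagons. Every other loop component in $W$ is closed or has both ends on the same boundary curve. No such component separates two loop sides of a piece, so all the loop sides of a piece border one monochromatic region. In particular, each hexagon contains a monochromatic tripod.

To pass from one hexagon to the other we may cross the $k$ arcs joining $U_x$ to $U_y$. Their directions alternate and $k$ is odd, so $S=\pm1$. The hexagon on the left of these arcs, seen going from $U_x$ to $U_y$, contains a counterclockwise tripod of colour $S$. The other hexagon contains a clockwise tripod of colour $-S$. A $-$ tripod excludes any $+$ tripod of the same orientation. Thus, on $G$, the event $A$ occurs exactly when $S=1$, and $A'$ occurs exactly when $S=-1$.

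Harris's inequality now gives

$$\mathbb E\big[\mathbb P(A|\mathcal F_i)\,\mathbb P(A'|\mathcal F_i)\big]\le\mathbb P(A\cap A')\le\mathbb P(G^c)\to0.$$

Hence $\mathbb E\operatorname{Var}(S|\mathcal F_i)\to0$ for every $i$, and (4) gives $\operatorname{Var}S\to0$. But $S$ is odd, so $\operatorname{Var}S=\mathbb P(G)\to1$.

*Case 3: $k=k_0$.* Take points $x_1,x_2,x_3$ at mutual distances at least $3r_3$. A chord that is regular at all three visits the discs $B(x_j,r_2)$ during three disjoint subarcs. One index $j$ is therefore in the middle.

Any two such chords have the same middle index. Indeed, in each of the three discs we can join them by a segment that meets them only at its ends. These segments are disjoint and lie in the part of $D$ between the two chords, so they meet both chords in the same order.

Let $E_j$ be the event that some chord is regular at the three points and has middle index $j$. Typically exactly one $E_j$ occurs, and it has at least $k_0$ witnesses. By (6), two of these witnesses do not conflict in layer $i$. Reimer's inequality therefore gives

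$$\mathbb P(E_j)\le\mathbb E\big[\mathbb P(E_j|\mathcal F_i)^2\big]+o(1).$$

This says that $\mathbb E\operatorname{Var}(1_{E_j}|\mathcal F_i)\to0$. By (4), each triple has a deterministic index $j(x_1,x_2,x_3)$ for which $E_j$ holds typically.

Now move one point, say $x_1$, to a neighbouring point $x_1'$ of $\Lambda$, keeping the mutual distances at least $3r_3$. Typically some chord is regular at all four points. Since $B(x_1',r_1)\subset B(x_1,r_2)$, this chord has the same middle index for both triples. Far enough along the sequence, the deterministic index is therefore unchanged by every such move. A succession of moves carries a nearly equilateral triple around its circumcircle, from $(x_1,x_2,x_3)$ to $(x_2,x_3,x_1)$. This relabelling changes the middle index, which is a contradiction. ∎

## 6. Loop order for periodic reference dimerizations

Here we prove theorem 1. The argument applies equally to the double-dimer ensemble. By ergodicity, the number $N_\infty$ of infinite loops is almost surely constant. We first show that it is finite.

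The infinite loops divide the plane into domains, whose adjacency graph is a tree. If a domain were bordered by three infinite loops, the monochromatic cluster along them could be cut into three infinite parts by removing a finite set. The counting argument of Burton and Keane [23] shows that this has probability zero in any translation-invariant colouring. The domains are therefore almost surely arranged in a line.

Let $X_n$ be the hexagon of sites within graph distance $n$ of the origin. In the appendix we show that $C$ can be changed on links inside $X_n$ so as to agree with $R_0$ at every site of $X_{n-5}$. The number of infinite loops meeting $X_n$ is unchanged, since it is half the number of infinite rays that leave $X_n$ and never return.

After the change, $X_{n-5}$ lies in a single domain. Every loop meeting $X_n$ is joined to this domain by a path of at most five links, so at most four other loops separate it from the domain. If the domains are arranged in a line, at most ten infinite loops can then meet $X_n$. All fillings of $X_n$ have equal conditional weight, so the change maps events of positive probability to events of positive probability. It follows that almost surely at most ten infinite loops meet $X_n$. Letting $n\to\infty$ gives $N_\infty\le10$.

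As $r'\to\infty$, the count $b(B(0,r),B(0,r'))$ decreases to the number of infinite loops meeting $B(0,r)$. Hence

$$\lim_{r\to\infty}\lim_{r'\to\infty}\lambda(r,r')=\log(1+N_\infty).$$

By taking $r_1$ large, and each later radius sufficiently large in turn, we can make all the $\lambda(r_i,r_j)$ arbitrarily close to this value. Proposition 3 then forces $N_\infty=0$.

Finally, suppose that only finitely many loops surround some triangle. The same is then true of every triangle. The colour of a triangle, multiplied by $-1$ for each loop surrounding it, does not depend on the triangle. Define this quantity to be zero when infinitely many loops surround each triangle. It is translation invariant, hence almost surely constant. It is also odd, so the constant is zero. This completes the proof of theorem 1. ∎

## 7. Loops on all length scales

We now assume threefold symmetry and prove theorem 2(a). To apply proposition 3 at every scale, we need a uniform bound on the number of crossings. Put $\rho_n=200^n\rho_0$, with $\rho_0\ge1$ generic, and write $\lambda_{ij}=\lambda(\rho_i,\rho_j)$.

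**Lemma 4.** *There is a constant $A_0$ such that, for each $J\ge1$, some constant $K(J)$ satisfies*

$$\lambda_{n,n+1}\le\max\{K(J),\lambda_{n-J,n}\}+A_0\quad\text{for all large } n. \tag{8}$$

*Proof.* Write $r=\rho_n$ and $r'=\rho_{n-J}$. In a square, either a loop arc joins the left and right sides, or a monochromatic path joins the top and bottom. A monochromatic path runs alongside any loop arc. Thus $B(0,r)$ always contains a monochromatic path whose ends are at least $r$ apart.

Cover $B(0,r)$ by discs of radius $r'/2$ centred in it, using a number of discs that depends only on $J$. Some fixed pair $I,I'$ of these discs is joined by such a path with probability at least $p_J>0$, where $p_J$ depends only on $J$. The vector $w$ between their centres has $r/2\le|w|\le2r$.

Let $N$ be the number of strands of $B(0,2r)$ that separate $I$ from $I'$. The strands cut this disc into pieces whose adjacency graph is a tree. The pieces meeting $I$ form a subtree, as do those meeting $I'$, and $N$ is the distance between these subtrees. There is therefore a path from $I$ to $I'$ in $B(0,2r)$ that meets loops at only $N$ points. Since $\mathbb P(N=0)\ge p_J$, lemma 2 gives

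$$\mathbb E\log(1+N)\le\sqrt{K_0/p_J}=:K(J).$$

Consider the equilateral triangle, centred at the origin, whose sides consist of 100 steps $w$ and 100 steps of each of the two rotations of $w$ by $\pm2\pi/3$. Its inradius exceeds $14r$ and its circumradius is less than $116r$. Choose points $z_1,\dots,z_{300}\in\Lambda$ within distance $q$ of the ends of successive steps. Once $r'\ge4q$, for each $j$ there is a symmetry of $\mathbb P$ that maps $I$ into $B(z_j,r')$ and $I'$ into $B(z_{j+1},r')$, with indices read cyclically.

We thus obtain 300 paths. The $j$th stays within $4r$ of the $j$th step and meets loops at $N_j$ points, where $N_j$ has the law of $N$. Join consecutive paths by segments inside the discs $B(z_j,r')$. The result is a closed curve in $B(0,120r)$ that winds around $B(0,r)$. Every chord of $B(0,200r)$ that meets $B(0,r)$ must meet this curve, so

$$b\big(B(0,r),B(0,200r)\big)\le\sum_{j=1}^{300}\Big[N_j+b\big(B(z_j,r'),B(z_j,r)\big)\Big].$$

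Denote the 600 terms on the right by $Y_l$. Then $\log(1+\sum_l Y_l)\le\log600+\max_l\log(1+Y_l)$. By lemma 2, the mean of this maximum exceeds the largest of the individual means by at most $\sqrt{600K_0}$. This proves (8), with $A_0=\log600+\sqrt{600K_0}$. ∎

Suppose that $\lambda_{n,n+1}$ is unbounded. Take $\varepsilon$ from proposition 3 with $\eta=1$. By Ramsey's theorem, we can choose $J$ with the following property: whenever the pairs from $J+1$ indices are divided into $\lceil A_0/\varepsilon\rceil$ classes, some six indices have all their pairs in one class.

Choose a large $n$ at which $\lambda_{n,n+1}$ exceeds all its earlier values and also exceeds $K(J)+A_0+1$. For $n-J\le i<j\le n$, monotonicity and (8) give

$$\lambda_{n,n+1}-A_0\le\lambda_{n-J,n}\le\lambda_{ij}\le\lambda_{i,i+1}\le\lambda_{n,n+1}.$$

Divide this range into intervals of length $\varepsilon$, and classify the pairs by the interval containing $\lambda_{ij}$. We obtain six radii that satisfy the hypothesis of proposition 3, although their $\lambda_{ij}$ all exceed 1. This contradiction shows that the $\lambda_{ij}$ are uniformly bounded.

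With this bound, the same use of Ramsey's theorem applies to any sufficiently long block of large indices. Taking $\eta=\frac12\log2$, we find $J'$ such that $\lambda_{n,n+J'}<\frac12\log2$ for all large $n$. The probability that a loop crosses the corresponding annulus is at most $\lambda_{n,n+J'}/\log2$. Enlarging the ratio of the radii to allow for small radii and arbitrary centres, we obtain a constant $M\ge2$ such that

$$\mathbb P\big(\text{a loop crosses from } B(x,r)\text{ to }\partial B(x,Mr)\big)\le\tfrac12\qquad\text{for all } x \text{ and } r\ge1. \tag{9}$$

An annulus that no loop crosses contains a monochromatic circuit around its centre. By (9) and colour symmetry, it contains a $+$ circuit with probability at least $1/4$. Consider the annuli about $x$ with radii $(2M)^jr$ and $M(2M)^jr$, for $j\ge0$. Let $a_j$ be the probability that none of the first $j$ contains a $+$ circuit. By (5),

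$$a_{j+1}\le\tfrac34a_j+Ke^{-c2^j},$$

so $a_j\le K(3/4)^j$. The same bound holds for $-$ circuits. Two nested circuits of opposite colours are separated by a loop, and this loop surrounds $B(x,r)$. Taking $j$ to be the number of these annuli inside $B(x,r')$ proves theorem 2(a). ∎

## 8. The fractal dimension of the longest loop

Loops do not cross one another. By theorem 2(a), a given site therefore lies on a loop of diameter at least $r$ with probability at most $Kr^{-c}$. A loop of length $s$ has diameter at least $c\sqrt s$, which gives the upper bound in theorem 2(c).

A loop of diameter at most $\sqrt L$ has length at most $KL$. The mean number of sites of $B(0,L)$ that lie on larger loops is at most $KL^{2-c/2}$. Markov's inequality gives the upper bound in theorem 2(b), with a smaller value of $c$.

For the lower bounds we use the roughness theorem of Aizenman and Burchard (theorem 1.3 of [24]). It concerns random families of polygonal curves of step $\delta$ in a fixed compact set. Its hypothesis is that there are an aspect ratio $\alpha$ and constants $K$ and $\beta<1$, independent of $\delta$, such that the following holds. Take any $k$ rectangles of aspect ratio $\alpha$ and length at least $\delta$, each separated from the others by at least its own diameter. Then the probability that all of them are traversed lengthwise is at most $K\beta^k$.

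Under this hypothesis there is $d>1$ such that, for each fixed $a>0$, covering any curve of diameter at least $a$ requires at least $Z_\delta\,\delta^{-d}$ sets of diameter $\delta$. Here $Z_\delta$ is a random variable, common to all these curves, that is stochastically bounded away from zero as $\delta\to0$.

Rescale $B(0,L)$ to the unit disc, and put $\delta=L^{-1/4}$ and $\alpha=8M$. Keep the loops in the disc whose diameter is at least $\alpha\delta$. Replace each by an inscribed polygonal curve, taking as each new vertex the first later point of the loop at distance $\delta$ from the previous vertex.

Suppose that one of these polygons traverses a rectangle of length $l\ge\delta$, and put $l'=\max(l,\alpha\delta)$. The original loop comes within $2l'/\alpha$ of the centre of the rectangle, and has diameter at least $l'$. It therefore crosses the annulus about that centre with radii $2l'/\alpha$ and $l'/4$. By (9), this has probability at most $1/2$.

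Now take $k$ rectangles as in the hypothesis, all meeting the unit disc, so that $k\le K\delta^{-2}=K\sqrt L$. The annuli of the rectangles with $l\ge\alpha\delta$ are at least $\delta/2$ apart. Among the other rectangles we can select a fixed fraction whose centres are at least $\alpha\delta$ apart. Using the larger of the two groups, we obtain at least $ck$ annuli separated by at least $L^{3/4}/2$ lattice spacings. Repeated use of (5) bounds the probability that all are crossed by

$$2^{-ck}+Ke^{-cL^{3/4}}\le K'2^{-ck},$$

where we used $k\le K\sqrt L$. This verifies the hypothesis.

Every polygon of diameter at least $a$ thus has at least $Z_\delta\,\delta^{-d}$ steps. In lattice units, the corresponding loop has length at least

$$Z_\delta\,\delta^{1-d}L=Z_\delta\,L^{1+(d-1)/4}.$$

By theorem 2(a), for large $L$ such a polygon exists with probability at least $1-Ka^c$. Letting $L\to\infty$ and then $a\to0$ proves the lower bound in theorem 2(b).

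Finally, put $s=L^{1+c}$. For large $L$, the mean number of sites of $B(0,L)$ on loops of length at least $s$ is at least $s/2$. The density of such sites is therefore at least $K^{-1}s/L^2=K^{-1}s^{-(1-c)/(1+c)}$. This gives the lower bound in theorem 2(c). ∎

## 9. Conclusions

We have derived loop condensation at the RK point of the triangular lattice QDM from the spectral gap established in [4]. For every periodic reference, including both references used by Herdman and Whaley, the transition loops are finite and infinitely nested. For threefold symmetric references and for the double-dimer ensemble, the loops obey scale-invariant bounds. The longest loop then grows with an exponent strictly between those of a straight line and of a space-filling curve.

We have not proved the values $D_f=7/4$ and $p=15/7$, nor that these exponents exist as limits. Power-law bounds for the columnar reference also remain open. Rotational symmetry enters only through lemma 4, so a uniform bound on $\lambda_{n,n+1}$ for that reference would extend theorem 2 to it.

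## Appendix. Joining two dimerizations

Let $C$ and $R_0$ be any two dimerizations of the plane, and let $n\ge10$. Write $\Gamma_j$ for the ring of sites at graph distance $j$ from the origin. We construct a dimerization that agrees with $C$ at all sites outside $X_n$, and with $R_0$ at all sites of $X_{n-5}$.

Keep the dimers of $C$ that have an end outside $X_n$, and the dimers of $R_0$ that have an end in $X_{n-5}$. A corner of $\Gamma_n$ may be left uncovered while both its neighbours on $\Gamma_n$ are covered. In that case $C$ matches it to the adjacent corner of $\Gamma_{n-1}$, and we keep this dimer too.

The number of uncovered sites is even. Indeed, the sites not covered by the retained dimers of $C$ are perfectly matched by the rest of $C$, and the retained dimers of $R_0$ cover an even number of them.

The uncovered sites consist of part of $\Gamma_n$, all of $\Gamma_{n-1}$ except possibly some corners, all of $\Gamma_{n-2}$ and $\Gamma_{n-3}$, and part of $\Gamma_{n-4}$. They induce a connected graph. Moreover, the uncovered neighbours of each uncovered site are consecutive among its six neighbours. Along the sides of the hexagon and at its inner corners, this follows because the middle rings are complete. At an outer corner it could fail only in the situation removed above. In that situation the two neighbours of the corner on $\Gamma_n$ are also covered, so the property holds at the nearby sites as well.

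Gordon, Orlovich and Werner [25] proved that a finite connected induced subgraph of the triangular lattice, with at least three sites and with every neighbourhood connected, has a Hamiltonian cycle. The only exception is a graph with 13 sites. Our graph therefore has a Hamiltonian cycle of even length, and placing dimers on alternate links of this cycle completes the dimerization.
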